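\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{rmq}{Remark}
\newtheorem{df}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lm}{Lemma}
\numberwithin{equation}{section}
\newcommand{\vr}{\varrho}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bmm}{\bm{m}}
\newcommand{\bn}{\bm{n}}
\newcommand{\tA}{\mathbb{A}}
\newcommand{\tE}{\mathbb{E}}
\newcommand{\tF}{\mathbb{F}}
\newcommand{\tI}{\mathbb{I}}
\newcommand{\tQ}{\mathbb{Q}}
\newcommand{\tS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Ov}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
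\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\title{Weak solutions for compressible Navier--Stokes equations with entropy
transport: the monatomic gas and adiabatic exponents below $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We study the three-dimensional compressible
Navier--Stokes system with transported entropy in a bounded domain with the
no-slip condition. For the conservative form of the entropy equation we obtain
global weak solutions whenever $\gamma\ge 5/3$. The previous range was
$\gamma\ge 9/5$, which contains no physical gas. For the transport form and the
potential temperature form we lower the threshold from $3/2$ to $9/8$. The main
new tool is a local bound on $\vr^{1/3}p$ in $L^1$. It is due to Serre for
inviscid gases, and we prove it for viscous gases and every $\gamma>1$.

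\section{Introduction}

This paper concerns a viscous gas whose entropy is neither produced nor
conducted. Let $\Omega\subset\R^3$ be a smooth bounded domain and
$Q_T=(0,T)\times\Omega$. The density $\vr$, the entropy $s$ and the velocity
$\bu$ obey
\begin{subequations}\label{sys}
\begin{align}
\partial_t\vr+\dv(\vr\bu)&=0,\label{cont}\\
\partial_t(\vr s)+\dv(\vr s\bu)&=0,\label{entC}\\
\partial_t(\vr\bu)+\dv(\vr\bu\otimes\bu)+\nabla p&=\dv\tS\label{mom}
\end{align}
\end{subequations}
in $Q_T$, with $\bu=\bm 0$ on $(0,T)\times\partial\Omega$. The constitutive laws
are
\begin{equation}\label{const}
p=\vr^\gamma\cT(s),\qquad
\tS=\mu(\nabla\bu+\nabla\bu^T)+\lambda\dv\bu\,\tI,\qquad
\gamma>1,\quad\mu>0,\quad 3\lambda+2\mu>0,
\end{equation}
where $\cT$ is continuous, positive and strictly monotone. We put
$\Theta=\cT^{1/\gamma}$ and $Z=\vr\Theta(s)$, so that $p=Z^\gamma$. For smooth
flows with positive density, \eqref{entC} is equivalent to the transport equation
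\begin{equation}\label{entT}
\partial_ts+\bu\cdot\nabla s=0,
\end{equation}
and also to the potential temperature equation
\begin{equation}\label{entZ}
\partial_tZ+\dv(Z\bu)=0 .
\end{equation}
For weak solutions these are three different problems.

Maltese, Mich\'alek, Mucha, Novotn\'y, Pokorn\'y and Zatorska \cite{M6} solved the
problems with \eqref{entT} and \eqref{entZ} for $\gamma>3/2$, building on
\cite{Lions,FNP,Mi,FKNZ}. For system \eqref{sys} they needed $\gamma\ge9/5$. The
reason is that the DiPerna--Lions theory \cite{DL} allows one to multiply
\eqref{entT} by $\vr$ when $\vr\in L^2$, and the classical estimate gives only
$\vr\in L^{5\gamma/3-1}$. The exponent $9/5$ reappears in the later work on
two-fluid models \cite{VWY,NP,Wen}.

In the barotropic case the threshold $3/2$ has recently been passed. Hong, Peng
and Zhu \cite{HPZ} reached $\gamma>4/3$ on the torus by proving $\vr\in L^r$ for
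$r<\gamma+1/6$, and they state an extension to bounded domains. Liu and Zhang
\cite{LZ} reached $\gamma>9/8$ in $\R^3$ by bounding the momentum in
$L^2_tH^{-\vartheta}_x$ with $\vartheta<1$. Neither paper treats variable
entropy, and the exponent $\gamma+1/6$ does not improve on $9/5$.

We solve system \eqref{sys} for $\gamma\ge5/3$, endpoint included
(Theorem~\ref{t1}), and the other two problems for $\gamma>9/8$
(Theorem~\ref{t2}). Both results rest on the estimate
\begin{equation}\label{serre}
\vr^{1/3}p\in L^1_{\rm loc}(Q_T)
\end{equation}
of Theorem~\ref{t3}. It gives $\vr\in L^{\gamma+1/3}_{\rm loc}$, which is better
than the classical exponent for all $\gamma<2$ and is new for barotropic flows
as well.

Serre \cite{Se} proved \eqref{serre} for the Euler equations by testing with the
gradient of a convex solution of a Monge--Amp\`ere equation in space and time. The
Hessian of that function is not controlled in $L^2$, so it cannot be paired with
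$\tS$. The remedy in \cite{HPZ} is to cap the Hessian and to use that the pressure
term is large wherever the cap is attained. This costs half of the gain. We use a
sequence of caps $\Lambda_j=2^j$ instead. Where the cap $\Lambda_j$ is attained,
the pressure term pays for a large additional second derivative in time. This
raises the Monge--Amp\`ere determinant, and so confines the next correction to a
set of measure $\Lambda_j^{-2-\alpha}$ with $\alpha>0$. The viscous errors are
then summable.

The exponent $9/8$ is not ours. Proposition~\ref{p:mom} is a local version of the
momentum estimate of \cite{LZ}, with the same threshold, and the way it is used in
Section~\ref{s:flux} is also found there. We include proofs because we need these
tools in a bounded domain and for a pressure that is not a function of $\vr$.

Section~\ref{s:2} contains the definitions and the results. Auxiliary facts are
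collected in Section~\ref{s:3} and the approximate solutions in
Section~\ref{s:4}. The two a priori estimates are proved in Sections~\ref{s:5}
and~\ref{s:6}. We remove the artificial pressure in Section~\ref{s:7} and derive
\eqref{entT} and \eqref{entC} in Section~\ref{s:8}.

\section{Weak solutions, existence results}\label{s:2}

We assume throughout that the initial data satisfy
\begin{equation}\label{data}
0\le\vr_0\in L^\gamma(\Omega),\quad \int_\Omega\vr_0>0,\quad
\vr_0|\bu_0|^2\in L^1(\Omega),\quad s_\star\le s_0\le s^\star ,
\end{equation}
where $[s_\star,s^\star]$ is a compact interval in the domain of $\cT$. We write
$[c_\star,c^\star]=\Theta([s_\star,s^\star])$ and $Z_0=\vr_0\Theta(s_0)$. Thus
$c_\star\vr_0\le Z_0\le c^\star\vr_0$ with $c_\star>0$, as in the construction of
\cite{M6}. We also write
\[
\bmm=\vr\bu,\qquad \tF=\vr\bu\otimes\bu+p\,\tI,\qquad \nu=2\mu+\lambda .
\]

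\subsection{Weak solutions to system \eqref{sys}}

We say that $r\in C_w([0,T];L^\gamma(\Omega))$ \emph{solves the continuity
equation with datum $r_0$} if $r\bu\in L^1(Q_T)$ and
\begin{equation}\label{wcont}
\int_\Omega r(t)\varphi(t)-\int_\Omega r_0\varphi(0)
=\int_0^t\!\!\int_\Omega r(\partial_t\varphi+\bu\cdot\nabla\varphi)
\end{equation}
for all $t\in[0,T]$ and $\varphi\in C^1([0,T]\times\Ov\Omega)$. It is
\emph{renormalized} if, after extension by zero,
\[
\partial_tb(r)+\dv(b(r)\bu)+(rb'(r)-b(r))\dv\bu=0\quad\text{in }\cD'((0,T)\times\R^3)
\]
for every $b\in C^1$ that is constant for large arguments.

\begin{df}\label{d1}
Let $\vr\ge0$, $s_\star\le s\le s^\star$ and $\bu\in L^2(0,T;W^{1,2}_0(\Omega))$.
The triple $(\vr,s,\bu)$ is a weak solution to system \eqref{sys} if:
\begin{description}
\item[(i)] $\vr$ solves the continuity equation with datum $\vr_0$;
\item[(ii)] $\vr s$ solves the continuity equation with datum $\vr_0s_0$;
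\item[(iii)] $\bmm\in C_w([0,T];L^{2\gamma/(\gamma+1)}(\Omega))$ and, for all
$t\in[0,T]$ and $\bm\psi\in C^1_c([0,T]\times\Omega;\R^3)$,
\[
\int_\Omega\bmm(t)\cdot\bm\psi(t)-\int_\Omega\vr_0\bu_0\cdot\bm\psi(0)
=\int_0^t\!\!\int_\Omega\big(\bmm\cdot\partial_t\bm\psi+(\tF-\tS):\nabla\bm\psi\big);
\]
\item[(iv)] for almost every $t\in(0,T)$,
\[
\int_\Omega\Big(\frac{\vr|\bu|^2}2+\frac{Z^\gamma}{\gamma-1}\Big)(t)
+\int_0^t\!\!\int_\Omega\tS:\nabla\bu
\le\int_\Omega\Big(\frac{\vr_0|\bu_0|^2}2+\frac{Z_0^\gamma}{\gamma-1}\Big).
\]
\end{description}
\end{df}

\begin{thm}\label{t1}
Let $\gamma\ge\frac53$ and assume \eqref{const}, \eqref{data}. Then system
\eqref{sys} has a weak solution. Moreover, for every continuous $B$, the function
$\vr B(s)$ solves the continuity equation with datum $\vr_0B(s_0)$.
\end{thm}

\subsection{Weak solutions to the systems with \eqref{entT} and \eqref{entZ}}

A bounded function $\zeta\in C_w([0,T];L^2(\Omega))$ \emph{solves the transport
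equation with datum $\zeta_0$} if, for all $t$ and $\varphi$ as in \eqref{wcont},
\[
\int_\Omega\zeta(t)\varphi(t)-\int_\Omega\zeta_0\varphi(0)
=\int_0^t\!\!\int_\Omega\zeta\big(\partial_t\varphi+\dv(\varphi\bu)\big).
\]

\begin{df}\label{d2}
Weak solutions to the system with \eqref{entT}, respectively \eqref{entZ}, are
defined as in Definition~\ref{d1}, with {\rm(ii)} replaced by the requirement that
$s$ solve the transport equation with datum $s_0$, respectively that $Z$ solve the
continuity equation with datum $Z_0$.
\end{df}

\begin{thm}\label{t2}
Let $\gamma>\frac98$ and assume \eqref{const}, \eqref{data}. Then there is a
triple $(\vr,s,\bu)$ that is a weak solution both to the system with \eqref{entT}
and to the system with \eqref{entZ}. The functions $\vr$ and $Z$ are renormalized,
$\vr\in L^{\gamma+1/3}_{\rm loc}(Q_T)$, and $B(s)$ solves the transport equation
for every continuous $B$.
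\end{thm}

Taking $s_\star=s^\star$, we obtain in particular weak solutions of the barotropic
no-slip problem for $\gamma>9/8$.

\subsection{A priori estimates}

The estimates use only the following structure.

\begin{df}\label{d3}
Let $\gamma>1$ and $M\ge1$. We call $(\vr,\bu,p,\tS)$ an $M$-flow if \eqref{cont}
and \eqref{mom} hold in $\cD'(Q_T)$, $\vr\ge0$, $\vr^\gamma\le Mp$, and
\[
\operatorname*{ess\,sup}_{0<t<T}\int_\Omega(\vr+\vr|\bu|^2+p)+\int_{Q_T}|\tS|^2\le M .
\]
\end{df}

\begin{thm}\label{t3}
For every compact $K\subset Q_T$ there is a constant $C=C(\gamma,M,K,Q_T)$ such
that every $M$-flow satisfies $\int_K\vr^{1/3}p\le C$.
\end{thm}

\begin{prop}\label{p:mom}
Let $\vartheta>\frac{11}{8\gamma+2}$ and $\chi\in C_c^\infty(Q_T)$. There is a
constant $C=C(\gamma,M,\vartheta,\chi,Q_T)$ such that every $M$-flow satisfies
$\|\chi\bmm\|_{L^2(0,T;H^{-\vartheta}(\R^3))}\le C$.
\end{prop}

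One can take $\vartheta<1$ exactly when $\gamma>9/8$.

\begin{rmq}
We do not reach the full range $\gamma>1$, and we do not prove that either
threshold is optimal. Existence remains open for $1<\gamma\le9/8$. For
$9/8<\gamma<5/3$, Theorem~\ref{t2} solves system \eqref{sys} when $\Theta$ is
affine, because $\vr s$ is then a linear combination of $\vr$ and $Z$. For general
$\cT$, equation \eqref{entC} remains open in this range.
\end{rmq}

\section{Auxiliary results}\label{s:3}

\subsection{Transport theory and commutators}

In this subsection $\bu\in L^2(0,T;W_0^{1,2}(\Omega))$, and functions are extended
by zero outside $\Omega$. The first lemma is part of the DiPerna--Lions theory
\cite{DL}; see also \cite[Section 3]{M6}.

\begin{lm}\label{l:DL}
{\rm(i)} If $\zeta_0$ takes values in a compact interval, the transport equation
has a solution with values in that interval. Every bounded solution $\zeta$ lies
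in $C([0,T];L^r(\Omega))$ for all $r<\infty$, and $B(\zeta)$ is a solution with
datum $B(\zeta_0)$ for every continuous $B$.

{\rm(ii)} Let $\partial_tw+\dv(w\bu)=f$ in an open set, with $w\in L^2_{\rm loc}$
and $f\in L^1_{\rm loc}$ there. Let $\zeta$ be as in {\rm(i)}, and let $b\in C^1$
have a bounded derivative. Then, in that set,
\[
\partial_t(w\zeta)+\dv(w\zeta\bu)=f\zeta,\qquad
\partial_tb(w)+\dv(b(w)\bu)+(wb'(w)-b(w))\dv\bu=b'(w)f .
\]
\end{lm}

Let $T_k(z)=kT_1(z/k)$, where $T_1$ is smooth, concave and nondecreasing,
$T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. The next lemma is due to
Feireisl \cite{Fe}; see \cite[Lemma 7]{M6}.

\begin{lm}\label{l:Fe}
Let $(Z_\delta,\bu_\delta)$ be renormalized solutions of the continuity equation,
with $Z_\delta\rightharpoonup Z$ in $L^1(Q_T)$ and $\bu_\delta\rightharpoonup\bu$
in $L^2(0,T;W^{1,2}_0)$. If
$\sup_k\limsup_\delta\|T_k(Z_\delta)-T_k(Z)\|_{L^r(Q_T)}<\infty$ for some $r>2$,
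then $(Z,\bu)$ is renormalized.
\end{lm}

Put $\cA=\nabla\Delta^{-1}$, $\cR=\nabla^2\Delta^{-1}$ and
$\cC[\bu,b]=\cR[b]\bu-\cR[b\bu]$ on $\R^3$. We use the Coifman--Meyer estimate
\cite[Section 10.17]{FN}
\begin{equation}\label{CM}
\|\cC[\bu,b]\|_{H^{1-3/r}}\le C_r\|\bu\|_{W^{1,2}}\|b\|_{L^r},\qquad 3<r<\infty .
\end{equation}
If $F\in L^1\cap H^{-1}$, $w\in H^1$ and $|F||w|\in L^1$, then
\begin{equation}\label{pair}
\langle F,w\rangle=\int Fw .
\end{equation}
To see this, truncate $w$, mollify it and use dominated convergence.

\subsection{Convex functions}

Let $d\in\{3,4\}$ and $q(y)=|y|^2/2$ on $\R^d$. Hessians of convex functions are
understood almost everywhere, in the sense of Alexandrov. Two such Hessians agree
almost everywhere on the set where the functions agree. We first recall the
regularization of Lasry and Lions \cite{LL}.

\begin{lm}\label{l:round}
Let $V\le O$ be convex, let $\tQ$ be a positive definite matrix, and put
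$\pi(y)=\frac12\tQ y\cdot y$. Assume that $\pi-O$ is convex, and let $\pi-W$ be
the convex envelope of $\pi-V$. Then $W\in C^{1,1}$, $V\le W\le O$,
$0\le D^2W\le\tQ$, and
\begin{equation}\label{sat}
\tQ^{-1}:D^2W\ge1\quad\text{a.e. in }\{V<W\}.
\end{equation}
We call $W$ the $\tQ$-rounding of $V$.
\end{lm}

\begin{proof}
Since $\pi-O$ is a convex minorant of $\pi-V$, we have $V\le W\le O$. The function
$W(y)$ is the supremum of $\sum t_i(V(y+z_i)-\pi(z_i))$ over convex combinations
with $\sum t_iz_i=0$. Hence $W$ is convex, and so is $\pi-W$. Suppose that $\pi-W$
had a positive definite Hessian at a point of $\{V<W\}$. The maximum of $\pi-W$
and its slightly raised tangent plane would then be a larger convex minorant of
$\pi-V$. Therefore $\tQ-D^2W$ is singular a.e. in $\{V<W\}$, which gives
\eqref{sat}.
\end{proof}

Consider finitely many pairs $(\tA_i,h_i)$, where $0\le h_i\in C_c(\R^d)$ and
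$\tA_i$ is a continuous field of positive definite matrices. A convex function $V$
is a \emph{subsolution} if $\tA_i:D^2V\ge h_i$ a.e. for all $i$. Only the values
of $\tA_i$ on $\supp h_i$ matter. Put
\[
\Sigma=\sum_i\int_{\R^d}\frac{h_i^d}{\det\tA_i}.
\]

\begin{lm}\label{l:obst}
Let $O\in C^{1,1}(\R^d)$ be convex with bounded Hessian. Assume that some
subsolution $V^0\le O$ equals $O$ outside a compact set. Then there is a largest
subsolution $V\le O$. It belongs to $C^{1,1}$, and $D=\{V<O\}$ satisfies
\begin{equation}\label{ABP}
\int_D\det D^2O=\int_D\det D^2V\le\Sigma .
\end{equation}
If $O=q$, then such a $V^0$ exists, $q-V\le C\Sigma^{2/d}$, and $D$ lies within
distance $C\Sigma^{1/d}$ of $\bigcup\supp h_i$.
\end{lm}

\begin{proof}
The singular part of the Hessian of a convex function is nonnegative. So the
subsolution inequalities can be read as inequalities between measures, and they
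are preserved by locally uniform limits. They are also preserved by taking the
maximum of two functions. Hence the supremum $V$ of all subsolutions below $O$ is
a subsolution.

Choose $\Lambda$ with $D^2O\le\Lambda\tI$ and $\Lambda\tA_i\ge h_i\tI$. By
\eqref{sat}, the $\Lambda\tI$-rounding of $V$ is a subsolution below $O$. It
therefore equals $V$, and $V\in C^{1,1}$.

Let $y\in D$ be a point where $V$ has a second order Taylor polynomial $P$. Suppose
that $D^2P>0$ and $\tA_i(y):D^2P>h_i(y)$ for all $i$. Fix a small $\eps>0$, and in
a sufficiently small ball $B_r(y)$ replace $V$ by
$\max\{V,\,P-\eps|\cdot-y|^2+\eps r^2/2\}$. This produces a larger subsolution
below $O$, which is impossible. So at almost every point of $D$ either
$\det D^2V=0$ or $\tA_i:D^2V=h_i$ for some $i$. In the second case
$\det D^2V\le h_i^d/\det\tA_i$ by the arithmetic--geometric mean inequality. This
proves the inequality in \eqref{ABP}. The equality holds because the determinant
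is a null Lagrangian and $V-O$ has compact support.

Now let $O=q$. For large $\Lambda$ and $R$ we may take for $V^0$ the radial
function that equals $q$ for $|y|\ge\Lambda R$ and has radial derivative
$\Lambda\min\{|y|,R\}$ for $|y|\le\Lambda R$. The function $f=q-V$ satisfies
$f\ge0$ and $D^2f\le\tI$, hence $|\nabla f|^2\le2f$. Thus $D$ contains a ball of
radius $\sqrt{2a}$, where $a=\max f$. Since $|D|\le\Sigma$, we get
$a\le C\Sigma^{2/d}$. Finally, let $y$ be farther than $\sqrt{2a}$ from
$\bigcup\supp h_i$. The tangent plane $L$ of $q$ at $y$ lies strictly below $V$
near these supports. So $\max\{V,L\}$ is a subsolution below $q$, and $V(y)=q(y)$.
\end{proof}

\begin{lm}\label{l:3d}
In Lemma~\ref{l:obst} let $d=3$ and $\tI\le D^2O\le\frac\Lambda2\tI$. Then the
$\Lambda\tI$-rounding $W$ of $V$ satisfies
\[
\int|D^2(W-O)|^2\le18\Lambda\Sigma,\qquad W-V\le\Sigma^{2/3}\Lambda^{-1/3}.
\]
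\end{lm}

\begin{proof}
The function $\phi=W-O$ vanishes outside $D$, and $|\Delta\phi|\le3\Lambda$. As
$\int_D\Delta\phi=0$ and $\Delta O\le3\det D^2O$, we have
$\int|\Delta\phi|\le2\int_D\Delta O\le6\Sigma$. The first bound follows from
$\int|D^2\phi|^2=\int|\Delta\phi|^2$.

Suppose that $a=W(x_0)-V(x_0)>0$. The function $\Lambda q-V$ is superlinear. Hence
$x_0$ is a convex combination of points where $W=V$, and on their convex hull $W$
equals a paraboloid $\Pi\ge W$ with $D^2\Pi=\Lambda\tI$. Let $x_1$ be one of these
points. Since $V$ lies above the tangent plane of $\Pi$ at $x_1$, we have
$a\le\frac\Lambda2|x_1-x_0|^2$.

Take $x\in[x_0,x_1]$ with $|x-x_0|\le\sqrt{a/\Lambda}$, and put
$\xi=\nabla\Pi(x)=\nabla W(x)$. The Legendre transforms satisfy
\[
O^*(\xi)\le W^*(\xi)=\xi\cdot x_0-\Pi(x_0)+\tfrac\Lambda2|x-x_0|^2,\qquad
V^*(\xi)\ge\xi\cdot x_0-\Pi(x_0)+a .
\]
So $g=V^*-O^*$ is at least $a/2$ on a segment of length $\sqrt{a\Lambda}$. Since
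$D^2O^*\le\tI$, the function $g+q$ is convex. Hence $g(\xi+z)+g(\xi-z)>0$ for
$\xi$ on that segment and $|z|<\sqrt a$. Thus $\{g>0\}$ contains half of a cylinder
and has measure at least $a\sqrt{a\Lambda}$. On the other hand
$\{g>0\}\subset\nabla V(D)$, and this set has measure at most $\Sigma$ by
\eqref{ABP}.
\end{proof}

\section{Approximation}\label{s:4}

Fix $\beta>\max\{\gamma,4\}$ and put $\zeta_0=1/\Theta(s_0)$. Choose smooth
functions $\vr_{0,\delta}>0$ and $\zeta_{0,\delta}\in[1/c^\star,1/c_\star]$, both
constant near $\partial\Omega$, and $\bu_{0,\delta}\in C_c^\infty(\Omega)$, such
that as $\delta\to0$
\[
\vr_{0,\delta}\to\vr_0\ \text{in }L^\gamma,\quad
\delta\!\int_\Omega\vr_{0,\delta}^\beta\to0,\quad
\zeta_{0,\delta}\to\zeta_0\ \text{a.e.},\quad
\sqrt{\vr_{0,\delta}}\,\bu_{0,\delta}\to\sqrt{\vr_0}\,\bu_0\ \text{in }L^2 .
\]
Set $Z_{0,\delta}=\vr_{0,\delta}/\zeta_{0,\delta}$.

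\begin{prop}[{\cite[Proposition 1]{M6}}]\label{p:app}
For each $\delta>0$ there are $\bu_\delta\in L^2(0,T;W_0^{1,2}(\Omega))$ and
$\vr_\delta,Z_\delta\in C_w([0,T];L^\beta(\Omega))$ with
$0\le c_\star\vr_\delta\le Z_\delta\le c^\star\vr_\delta$ and the following
properties. Both $\vr_\delta$ and $Z_\delta$ are renormalized solutions of the
continuity equation with the above data. Conditions {\rm(iii)} and {\rm(iv)} of
Definition~\ref{d1} hold with the pressure
$p_\delta=Z_\delta^\gamma+\delta Z_\delta^\beta$ and the internal energy
$Z_\delta^\gamma/(\gamma-1)+\delta Z_\delta^\beta/(\beta-1)$.
\end{prop}

The construction at fixed $\delta$ in \cite{M6} draws its integrability from
$\delta Z^\beta$ and uses only $\gamma>1$. The condition $\gamma>3/2$ enters there
through the bounds that are uniform in $\delta$, which we do not use.

By the energy inequality, the approximate solutions are $M$-flows with $M$
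independent of $\delta$, and $\bu_\delta$ is bounded in $L^2(0,T;W^{1,2}_0)$.

Let $\zeta_\delta$ solve the transport equation with velocity $\bu_\delta$ and
datum $\zeta_{0,\delta}$, with values in $[1/c^\star,1/c_\star]$. By
Lemma~\ref{l:DL}, $w=\vr_\delta-Z_\delta\zeta_\delta\in L^2$ solves the continuity
equation with datum $0$. Extend $w$ and $\bu_\delta$ by zero to $t<0$ and
renormalize with $\sqrt{w^2+\eps^2}$. As $\eps\to0$ we find that $\int|w|$ is
constant in time. Hence
\begin{equation}\label{rzeta}
\vr_\delta=Z_\delta\zeta_\delta .
\end{equation}

\section{Estimate of the density: proof of Theorem \ref{t3}}\label{s:5}

Adding a constant to $p$ does not change \eqref{mom}. In this section and the next
we therefore assume $p\ge1$, so that also $\vr\le Cp$.

\subsection{The space--time tensor}

Fix an open set $Q'$ with $K\subset Q'\Subset Q_T$, and $\chi\in C_c(Q')$ with
$1_K\le\chi\le1$. A subscript $\eps$ denotes mollification in $y=(t,x)$. Constants
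$C$ do not depend on $\eps$. Put
\[
r=\vr_\eps+1,\qquad P=p_\eps,\qquad
\tA=\begin{pmatrix}r&\bmm_\eps^T\\ \bmm_\eps&\tF_\eps\end{pmatrix}.
\]
Test \eqref{cont} with $\partial_t\phi$ and \eqref{mom} with $\nabla_x\phi$. This
gives
\begin{equation}\label{id4}
\int\tA:D^2\phi=\int\tS_\eps:D_x^2\phi\qquad\text{for all }\phi\in C^{1,1}_c(Q').
\end{equation}
Jensen's inequality gives $r^\gamma\le CP$. The matrix $\tA-P\diag(0,1,1,1)$ is
positive semidefinite. Hence, with $\bm v=\bmm_\eps/r$,
\begin{equation}\label{lowA}
\tA\xi\cdot\xi\ge r(\xi_0+\bm v\cdot\xi')^2+P|\xi'|^2\quad\text{for }\xi=(\xi_0,\xi'),
\qquad \det\tA\ge rP^3 .
\end{equation}

Let $Y=\int\chi r^{1/3}P$ and $h=\kappa\chi r^{1/3}P$, where $\kappa^4Y=\sigma_0$.
For the single pair $(\tA,h)$ we have $\Sigma\le\sigma_0$. We fix
$\sigma_0\in(0,1]$, depending only on $\chi$ and $Q'$, so small that for $O=q$ the
set $D$ of Lemma~\ref{l:obst} is compactly contained in $Q'$. We shall prove that
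\begin{equation}\label{goal}
\int h\le C .
\end{equation}
Since $\int h=\sigma_0^{1/4}Y^{3/4}$, the theorem then follows from Fatou's lemma.

\subsection{Construction of the test functions}

Set
\[
\alpha=\tfrac14\big(1-\tfrac1\gamma\big),\qquad\Lambda_j=2^j,\qquad
\tE_j=\Lambda_j^{-\alpha}\diag(\Lambda_j^{1+4\alpha},1,1,1),
\]
so that $\det\tE_j=\Lambda_j$. Choose $J$ with $\Lambda_JP\ge2h$. Then choose $B$
so large that $\tQ=\diag(B,1,1,1)$ satisfies
\begin{equation}\label{B}
\tA\ge\tfrac12P\,\tQ^{-1}\ \text{ in }Q',\qquad
\tE_j\le\Lambda_j^{-\alpha}\tQ\ \text{ for }0\le j\le J .
\end{equation}
This is possible by \eqref{lowA}, because $P$ and $\bm v$ are bounded in $Q'$. The
numbers $J$ and $B$ depend on $\eps$, but no constant below depends on them.

Start with $O_0=q$. Given $O_j$ with $D^2O_j\le\Lambda_j\tQ$, let $V_j$ be the
largest subsolution below $O_j$ and let $W_j$ be its $\Lambda_j\tQ$-rounding. Put
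\[
D_j=\{V_j<O_j\},\qquad U_j=\{V_j<W_j\},\qquad\phi_j=W_j-O_j,\qquad
O_{j+1}=W_j+\tfrac12\tE_jy\cdot y .
\]
Then $D^2O_{j+1}\le\Lambda_{j+1}\tQ$. The function $V_j+\frac12\tE_jy\cdot y$ is a
subsolution below $O_{j+1}$ and equals it outside $U_j$. So the construction can
be continued up to $j=J$, and
\[
D_{j+1}\subset U_j\subset D_j\subset D_0\Subset Q' .
\]

By \eqref{sat} and \eqref{B}, almost everywhere in $U_j$ we have
\begin{equation}\label{onU}
\tA:D^2W_j\ge\tfrac12\Lambda_jP,\qquad
\det D^2O_{j+1}\ge(\tE_j^{-1}:D^2W_j)\det\tE_j\ge\Lambda_j^{2+\alpha}.
\end{equation}
The second inequality and \eqref{ABP} give $|D_{j+1}|\le\Lambda_j^{-2-\alpha}$.
Also $|D_0|\le1$. The spatial Hessian of $\phi_j$ is bounded by $C\Lambda_j$ and
vanishes a.e. outside $D_j$. Therefore
\begin{equation}\label{small}
|U_j|\le|D_j|\le C\Lambda_j^{-2-\alpha},\qquad
\Big|\int\tA:D^2\phi_j\Big|\le\|\tS\|_{L^2}\|D_x^2\phi_j\|_{L^2}
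\le C\Lambda_j^{-\alpha/2},
\end{equation}
where we used \eqref{id4}.

\subsection{Summation}

Define
\[
X_j=\int_{U_j}\tA:D^2W_j+\int_{Q'\setminus U_j}h .
\]
Outside $U_j$ we have $W_j=V_j$, hence $\tA:D^2W_j\ge h$ a.e. there. In particular
\[
X_0\le\int_{Q'}\tA:D^2W_0=\int_{Q'}\tr\tA+\int\tA:D^2\phi_0\le C .
\]
Since $U_{j+1}\subset U_j$ and $\phi_{j+1}$ vanishes outside $U_j$, we likewise get
\begin{equation}\label{rec}
X_{j+1}\le\int_{U_j}\tA:D^2W_{j+1}+\int_{Q'\setminus U_j}h
=X_j+\int_{U_j}\tA:\tE_j+\int\tA:D^2\phi_{j+1}.
\end{equation}
The middle term is at most $C\Lambda_j^{-\alpha}+\Lambda_j^{1+3\alpha}\int_{U_j}r$.
By H\"older's inequality, \eqref{onU} and \eqref{small},
\[
\Lambda_j^{1+3\alpha}\int_{U_j}r
\le C\Lambda_j^{1+3\alpha}|U_j|^{1-\frac1\gamma}\Big(\int_{U_j}P\Big)^{\frac1\gamma}
\le C\Lambda_j^{3\alpha-1+\frac1\gamma}X_j^{\frac1\gamma}
\le C\Lambda_j^{-\alpha}(1+X_j).
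\]
Thus \eqref{rec} becomes $1+X_{j+1}\le(1+C2^{-j\alpha/2})(1+X_j)$, and $X_J\le C$.
Finally $\tA:D^2W_J\ge\frac12\Lambda_JP\ge h$ a.e. in $U_J$. So $\int h\le X_J$,
which proves \eqref{goal} and Theorem~\ref{t3}.

\section{Estimate of the momentum: proof of Proposition \ref{p:mom}}\label{s:6}

It suffices to bound $\chi\bmm$ in $L^2(I_0;H^{-\vartheta})$, where now
$\chi\in C_c^\infty(\Omega)$ and $I_0$ is an interval of length $\tau_0\le1$ with
$3I_0\Subset(0,T)$. Here $kI$ is the concentric dilate of $I$. Fix a compact
neighbourhood $K$ of $\supp\chi$ and an open set $\Omega'$ with
$K\subset\Omega'\Subset\Omega$.

Fix an integer $J$; constants may depend on it. For a large integer $N$ and
$0\le j\le J$, let $\cI_j$ be the partition of $I_0$ into intervals of length
$\tau_j=\tau_0N^{-j}$. Put $\ell=\tau_J$.

\subsection{Reduction to time averages of the stress}

Let $\omega^0\in C_c^\infty(B_1)$ and $0\le\omega\in C_c^\infty(B_2)$ have integral
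one, with $\omega>0$ on $\Ov{B_1}$. A subscript $\ell$ denotes spatial convolution
with $\omega_\ell=\ell^{-3}\omega(\cdot/\ell)$. Put $\bn=(\chi\bmm)*\omega^0_\ell$
and $e=\vr|\bu|^2$. For $I\in\cI_J$, let $\tF_I$, $p_I$ and $S_I$ be the averages
over $t\in I$ of $\tF_\ell$, $p_\ell$ and $|\tS|_\ell$.

We have $|\bn|\le C\tr\tF_\ell$, and the momentum equation gives
$\ell|\partial_t\bn|\le C(\tr\tF_\ell+|\tS|_\ell)$. Since $|I|=\ell$,
\begin{equation}\label{supn}
\sup_{t\in I}|\bn(t,x)|\le C_1\big(\tr\tF_I(x)+S_I(x)\big).
\end{equation}
Also $|\bn|^2\le C\vr_\ell e_\ell$ and $|\bn|+e_\ell\le C\ell^{-3}$. For a dyadic
number $R$ with $1\le R\le C\ell^{-3}$ define
\[
G_I=\{x\in K:\ 2C_1\tr\tF_I(x)\ge R\},\qquad P_I=\int_{G_I}p_I,\qquad
\kappa=\frac4{4\gamma+1}<\frac67 .
\]

Let $t\in I$ and $R<|\bn(t,x)|\le2R$. If $x\notin G_I$, then $|\bn|\le4C_1S_I$ by
\eqref{supn}. These points contribute at most $C$ to $\iint|\bn|^2$. If
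$x\in G_I$, we use $1-\kappa/4=\gamma\kappa$ to write
\[
|\bn|^2\le CR^{\kappa/2}(\vr_\ell e_\ell)^{1-\kappa/4}
\le CR^{\kappa/2}\ell^{-9\kappa/4}\,p_\ell^{\kappa}\,e_\ell^{1-\kappa}.
\]
H\"older's inequality then yields
\begin{equation}\label{level}
\iint_{\{t\in I_0,\ R<|\bn|\le2R\}}|\bn|^2
\le C+C\ell^{-11\kappa/4}\sum_{I\in\cI_J}\ell\,\big(\sqrt{R\ell}\,P_I\big)^\kappa .
\end{equation}

For a dyadic number $H\ge1$, let $\mathcal P$ be the set of $I\in\cI_J$ with
$H<\sqrt{R\ell}\,P_I\le2H$, and let $\theta=\ell\,\#\mathcal P$. We prove belowthat
\begin{equation}\label{weak}
\theta H^{6/7}\le CN^{9/7}.
\end{equation}
Since $\kappa<6/7$, the last sum in \eqref{level} is then at most $CN^{9/7}$. There
are at most $C\log N$ values of $R$, and $N\le\ell^{-1/J}$. Hence
\[
\int_{I_0}\|(\chi\bmm)*\omega^0_\ell\|_{L^2}^2
\le C\ell^{-\frac{11}{4\gamma+1}-\frac2J}.
\]
This controls the frequencies $|\xi|\le c/\ell$ of $\chi\bmm$. The ratio of
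consecutive admissible values of $\ell$ is at most $2^J$. Taking $J$ large and
summing over dyadic shells proves the proposition.

\subsection{Proof of \eqref{weak}}

Assume $\theta>0$, and put $\sigma=\theta^{-2/3}\ge1$ and
$\Lambda=c_0\sqrt{R\ell}\,(\sigma/H)^{1/3}$. For $I\in\mathcal P$ let
$h_I=\Lambda\chi_Ip_I$. Here $1_{G_I}\le\chi_I\le1$ is continuous and supported so
close to $G_I$ that $\int\chi_Ip_I\le2P_I$ and $4C_1\tr\tF_I\ge R$ on its support.
Since $\tF_I\ge p_I\tI$, we have $\det\tF_I\ge\frac13p_I^2\tr\tF_I$. So, for small
$c_0$,
\[
\int\frac{h_I^3}{\det\tF_I}\le\frac{C\Lambda^3P_I}R\le\sigma_0\sigma\ell,
\qquad\Lambda\le\frac{\sqrt\sigma}\ell ,
\]
where $\sigma_0\le1$ is any prescribed positive constant.

To each $I\in\cI_j$ we attach the pairs $(\tF_{I'},h_{I'})$ with
$I'\in\mathcal P$ and $I'\subset I$. The corresponding number $\Sigma=\Sigma_I$
satisfies
\begin{equation}\label{Sig}
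\Sigma_I\le\sigma\tau_j,\qquad
\sum_{I\in\cI_j}\Sigma_I\le\sigma_0\sigma\theta=\sigma_0\sigma^{-1/2}.
\end{equation}
We fix $\sigma_0$ so that, for $I_0$ and $O=q$, the set $D$ of Lemma~\ref{l:obst}
is compactly contained in $\Omega'$.

Put $\Lambda_j=\sqrt\sigma N^2/\tau_j$ and $O_{I_0}=q$. For $I\in\cI_j$, let $V_I$
be the largest subsolution below $O_I$ for the pairs attached to $I$. Let $W_I$ be
its $\Lambda_j\tI$-rounding, and $\phi_I=W_I-O_I$. For each child
$I'\in\cI_{j+1}$ of $I$, set $O_{I'}=W_I+q$. Then $V_I+q$ is a subsolution for
$I'$ below $O_{I'}$, so
\[
|\phi_{I'}|\le W_I-V_I .
\]
In particular every $\phi_I$ has compact support in $\Omega'$. Lemma~\ref{l:3d}
applies at each step. With \eqref{Sig} it gives
\[
\|D^2\phi_I\|_{L^2}^2\le18\Lambda_j\Sigma_I,\qquad
W_I-V_I\le(\sigma\tau_j)^{2/3}\Lambda_j^{-1/3}\le\tau_{j+1}^2\Lambda_j .
\]
On $\{V_I<W_I\}$ we have $\tF_\ell:D^2W_I\ge\Lambda_jp_\ell$ by \eqref{sat}. As
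$\vr_\ell\le Cp_\ell$, it follows that
\begin{equation}\label{absorb}
\tau_{j+1}^{-2}\vr_\ell|\phi_{I'}|\le C\,\tF_\ell:D^2W_I\qquad\text{a.e.}
\end{equation}

Choose $\psi_I\in C_c^\infty(3I)$ with $1_{2I}\le\psi_I\le1$ and
$|\psi_I''|\le C|I|^{-2}$. Test \eqref{mom} with $\psi_I\nabla\phi_I$ and
\eqref{cont} with $\psi_I'\phi_I$, after mollification. This gives
\begin{equation}\label{id3}
\iint\psi_I\tF_\ell:D^2\phi_I
=\iint\psi_I''\vr_\ell\phi_I+\iint\psi_I\tS_\ell:D^2\phi_I .
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{Sig}, the viscous terms summed over
$\cI_j$ are at most $C(\tau_j\Lambda_j\sum\Sigma_I)^{1/2}\le CN$. Define
\[
Y_j=\sum_{I\in\cI_j}\int_0^T\!\!\int_{\Omega'}\psi_I\,\tF_\ell:D^2W_I .
\]
Since $|\phi_{I_0}|\le C$, identity \eqref{id3} gives $Y_0\le CN$. The children of
$I$ satisfy $W_{I'}=W_I+q+\phi_{I'}$ and $\sum1_{3I'}\le3\psi_I$. So \eqref{absorb}
and \eqref{id3} give $Y_{j+1}\le CY_j+CN$. Hence $Y_J\le CN$.

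For $I\in\mathcal P$ we have $\tF_I:D^2W_I\ge h_I$ a.e. This holds where $W_I=V_I$
because $V_I$ is a subsolution, and elsewhere by \eqref{sat} because
$\Lambda_J\ge\Lambda$. Therefore
\[
CN\ge Y_J\ge\ell\Lambda\sum_{I\in\mathcal P}P_I\ge c_0\,\theta^{7/9}H^{2/3},
\]
which is \eqref{weak}.

\section{Passing to the limit in the artificial pressure term}\label{s:7}

Let $\gamma>9/8$ and fix $\vartheta\in(\frac{11}{8\gamma+2},1)$. We pass to
subsequences without relabelling. A bar denotes a weak limit as $\delta\to0$.

\subsection{Limit passage based on the a priori estimates}

The energy bounds and the equations give
\begin{gather*}
\vr_\delta\to\vr,\ \ Z_\delta\to Z\ \text{ in }C_w([0,T];L^\gamma),\qquad
\bmm_\delta\to\bmm\ \text{ in }C_w([0,T];L^{2\gamma/(\gamma+1)}),\\
\bu_\delta\rightharpoonup\bu\ \text{ in }L^2(0,T;W^{1,2}_0).
\end{gather*}

We first identify the fluxes. Let $r_\delta$ be $\vr_\delta$ or $Z_\delta$, with
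limit $r$. Let $\bu_\delta^k$ be $\bu_\delta$ truncated at length $k$, with weak
limit $\bu^k$. Spatial mollifications of $\bu_\delta^k$ approximate it in
$L^1(0,T;L^{\gamma/(\gamma-1)})$, uniformly in $\delta$. Hence
$r_\delta\bu_\delta^k\rightharpoonup r\bu^k$. The $L^1$ norms of
$r_\delta(\bu_\delta-\bu_\delta^k)$ and $\bu_\delta-\bu_\delta^k$ are at most
$C/k$. Letting $k\to\infty$ gives $\Ov{r\bu}=r\bu$. So $\bmm=\vr\bu$, and both
$\vr$ and $Z$ solve the continuity equation. Condition (iv) follows by lower
semicontinuity.

By Proposition~\ref{p:mom} and interpolation with the convergence in
$C([0,T];H^{-3})$,
\begin{equation}\label{mstrong}
\chi\bmm_\delta\to\chi\bmm\quad\text{in }L^2(0,T;H^{-\vartheta})
\qquad\text{for all }\chi\in C_c^\infty(Q_T).
\end{equation}
Together with \eqref{pair}, this gives
$\vr_\delta\bu_\delta\otimes\bu_\delta\to\vr\bu\otimes\bu$ in $\cD'(Q_T)$.

By Theorem~\ref{t3}, $Z_\delta^{1/3}p_\delta$ is bounded in $L^1_{\rm loc}(Q_T)$.
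Hence $\delta Z_\delta^\beta\to0$ in $L^1_{\rm loc}$, and
$Z_\delta^\gamma\rightharpoonup\Ov{Z^\gamma}$ in $L^{1+1/(3\gamma)}_{\rm loc}$. So
\eqref{mom} holds in $\cD'(Q_T)$ with the pressure $\Ov{Z^\gamma}$. Condition (iii)
with this pressure follows from the weak continuity of $\bmm$.

\subsection{Effective viscous flux}\label{s:flux}

\begin{lm}\label{l:flux}
Let $b_\delta$ be bounded in $L^\infty(Q_T)$ and $f_\delta$ in $L^2(Q_T)$. Assume
that, after extension by zero,
$\partial_tb_\delta+\dv(b_\delta\bu_\delta)=f_\delta$ in $\cD'((0,T)\times\R^3)$.
Then
\[
\Ov{Z^\gamma b}-\Ov{Z^\gamma}\;\Ov b
=\nu\big(\Ov{b\dv\bu}-\Ov b\dv\bu\big)\quad\text{a.e. in }Q_T .
\]
\end{lm}

\begin{proof}
We have $b_\delta\to\Ov b$ in $C_w([0,T];L^r)$ for all $r<\infty$. Hence
$\cA[b_\delta]\to\cA[\Ov b]$ locally uniformly. Moreover $b_\delta$ and
$\cR[b_\delta]$ converge strongly in $L^2(0,T;H^{-1}_{\rm loc})$, so their products
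with $\bu_\delta$ converge weakly. In particular
$\partial_t\Ov b+\dv(\Ov b\bu)=\Ov f$.

Let $\chi\in C_c^\infty(Q_T)$. We claim that the approximate solutions with
$(b,f)=(b_\delta,f_\delta)$, and the limit with
$(p,b,f)=(\Ov{Z^\gamma},\Ov b,\Ov f)$, both satisfy
\begin{equation}\label{fluxid}
\begin{aligned}
\iint\chi(p-\nu\dv\bu)b={}&-\int_0^T\big\langle\chi\bmm,\ \cC[\bu,b]+\cA[f]\big\rangle
+2\mu\iint\bu\cdot\big(b\nabla\chi-\cR[b]\nabla\chi\big)\\
&-\iint\big(\bmm\,\partial_t\chi+(\tF-\tS)\nabla\chi\big)\cdot\cA[b].
\end{aligned}
\end{equation}
Let $b^\eps$ be a spatial mollification of $b$. By the Friedrichs commutator lemma,
$f^\eps=\partial_tb^\eps+\dv(b^\eps\bu)$ tends to $f$ in $L^2(0,T;L^r)$ for all
$r<2$. The field $\chi\cA[b^\eps]$ has its gradient in $L^\infty$ and its time
derivative in $L^2(0,T;L^\infty)$, so it is an admissible test function in
\eqref{mom}. We have
\[
(\partial_t+\bu\cdot\nabla)\cA[b^\eps]=\cC[\bu,b^\eps]+\cA[f^\eps],
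\]
and \eqref{pair} applies to the product of this function with $\chi\bmm$.
Integrating by parts twice in $\iint\chi\tS:\cR[b^\eps]$, we obtain \eqref{fluxid}
for $(b^\eps,f^\eps)$. By \eqref{CM} and Sobolev embedding,
$\cC[\bu,b^\eps]+\cA[f^\eps]$ converges in $L^2(0,T;H^\vartheta_{\rm loc})$ as
$\eps\to0$. The other terms converge by dominated convergence. This proves the
claim.

Now let $\delta\to0$ in \eqref{fluxid}. By \eqref{CM},
$\cC[\bu_\delta,b_\delta]+\cA[f_\delta]$ is bounded in
$L^2(0,T;H^\vartheta_{\rm loc})$, and its weak limit is
$\cC[\bu,\Ov b]+\cA[\Ov f]$. So the first term on the right converges by
\eqref{mstrong}. The second converges by the first paragraph of the proof. In the
third, one factor is bounded in $L^1$ and converges in distributions, while the
other converges uniformly. Comparing with \eqref{fluxid} for the limit proves the
lemma.
\end{proof}

\subsection{Strong convergence of $Z_\delta$}

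We follow \cite{Fe,FNP}. Let $\omega_k=\Ov{|T_k(Z_\delta)-T_k(Z)|^{\gamma+1}}$. For
$y,z\ge0$ we have $(z^\gamma-y^\gamma)(T_k(z)-T_k(y))\ge|T_k(z)-T_k(y)|^{\gamma+1}$.
Also $\Ov{Z^\gamma}\ge Z^\gamma$ and $\Ov{T_k(Z)}\le T_k(Z)$. Hence
Lemma~\ref{l:flux} with $b_\delta=T_k(Z_\delta)$ gives
\begin{equation}\label{osc}
\omega_k\le\Ov{Z^\gamma T_k(Z)}-\Ov{Z^\gamma}\;\Ov{T_k(Z)}
=\nu\big(\Ov{T_k(Z)\dv\bu}-\Ov{T_k(Z)}\dv\bu\big)\quad\text{a.e. in }Q_T .
\end{equation}
The right-hand side is the weak limit of
$\nu(T_k(Z_\delta)-T_k(Z))\dv(\bu_\delta-\bu)$. Its integral over $Q_T$ is thus at
most $C(\iint\omega_k)^{1/(\gamma+1)}$. So $\iint\omega_k\le C$ uniformly in $k$,
and $Z$ is renormalized by Lemma~\ref{l:Fe}.

Let $L_k(z)=z\int_1^zT_k(y)y^{-2}\,dy$. This function is convex, affine for large
$z$, and satisfies $zL_k'-L_k=T_k$. It is an admissible renormalization, by the
conservation of $\int Z$ and approximation near $z=0$. We use it for $Z_\delta$ on
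$(0,t)$, and for $Z$ on $(t_1,t)$ with $t_1\to0$. Since $\int L_k$ is weakly lower
semicontinuous, for almost every $t$ we get
\[
\int_0^t\!\!\int_\Omega\Ov{T_k(Z)\dv\bu}
\le\int_\Omega L_k(Z_0)-\int_\Omega L_k(Z(t))
\le\int_0^t\!\!\int_\Omega T_k(Z)\dv\bu .
\]
With \eqref{osc} this gives
\[
\iint\omega_k\le\nu\iint\big(T_k(Z)-\Ov{T_k(Z)}\big)\dv\bu .
\]
As $k\to\infty$, the difference $T_k(Z)-\Ov{T_k(Z)}$ tends to zero in $L^1$ and
stays bounded in $L^{\gamma+1}$. It therefore tends to zero in $L^2$, and
$\iint\omega_k\to0$. Consequently $Z_\delta\to Z$ in $L^1(Q_T)$, and
$p_\delta\to Z^\gamma$ in $L^1_{\rm loc}(Q_T)$.

\section{Proof of the existence theorems}\label{s:8}

\subsection{The case $\gamma>\frac98$: proof of Theorem \ref{t2}}

We recover the entropy as in \cite{Mi,M6}. Let $\zeta$ be the limit of
$\zeta_\delta$ in $C_w([0,T];L^2)$. Apply Lemma~\ref{l:flux} with
$b_\delta=\zeta_\delta$ and $f_\delta=\zeta_\delta\dv\bu_\delta$. Its left-hand side
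vanishes because $Z_\delta^\gamma$ converges strongly. So
$\Ov{\zeta\dv\bu}=\zeta\dv\bu$, and $\zeta$ solves the transport equation with
datum $\zeta_0$. By \eqref{rzeta}, $\vr=Z\zeta$.

Put $s=\Theta^{-1}(1/\zeta)$. Then $Z=\vr\Theta(s)$, and the pressure is
$\vr^\gamma\cT(s)$. By Lemma~\ref{l:DL}(i), $s$ and every $B(s)$ solve the
transport equation. The local integrability of $\vr$ is given by Theorem~\ref{t3}.

It remains to renormalize $\vr$. Let $b$ be constant on $[z_0,\infty)$, and let
$k\ge c^\star z_0$. By Lemma~\ref{l:DL}(ii), the bounded function $w=T_k(Z)\zeta$
satisfies $\partial_tw+\dv(w\bu)=(T_k(Z)-ZT_k'(Z))\zeta\dv\bu$. Where $Z\le k$, we
have $w=\vr$ and the source vanishes. Elsewhere both $w$ and $\vr$ are at least
$z_0$. Renormalizing $w$ with $b$ therefore gives the equation for $b(\vr)$.

\subsection{The case $\gamma\ge\frac53$: proof of Theorem \ref{t1}}

Let $(\vr,s,\bu)$ be any weak solution to the system with \eqref{entT}. One exists
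by Theorem~\ref{t2}. It is an $M$-flow and $\gamma+\frac13\ge2$, so
Theorem~\ref{t3} gives $\vr\in L^2_{\rm loc}(Q_T)$. By Lemma~\ref{l:DL},
\begin{equation}\label{inner}
\partial_t(\vr B(s))+\dv(\vr B(s)\bu)=0\quad\text{in }\cD'(Q_T),
\end{equation}
and $\vr B(s)\in C_w([0,T];L^\gamma)$ with initial value $\vr_0B(s_0)$.

Theorem~\ref{t3} gives no information at the boundary, so we must still exclude a
flux through it. Let $d(x)=\operatorname{dist}(x,\partial\Omega)$,
$u_n=\bu\cdot\nabla d$ and $L_\eps=(0,T)\times\{d<\eps\}$. Choose $d_0$ so that $d$
is smooth in $\{d<2d_0\}$. Let $\chi$ be smooth, equal to $1$ on $[0,d_0]$ and
supported in $[0,2d_0)$. For $0<\eps'<\eps<d_0$ put
\[
\bm\psi=\big(\min\{d,\eps\}-\eps'\big)_+\chi(d)\nabla d .
\]
This field is Lipschitz with compact support in $\Omega$, hence admissible in (iii)
by mollification. It satisfies $|\bm\psi|\le\eps$ and
\[
\nabla\bm\psi=1_{\{\eps'<d<\eps\}}\nabla d\otimes\nabla d+O(\eps).
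\]
The viscous term in (iii) is at most $C\eps^{1/2}$. Letting $\eps'\to0$ gives
$\int_{L_\eps}(\vr u_n^2+p)\le C\eps^{1/2}$. Since $\vr^{5/3}\le1+Cp$, also
$\int_{L_\eps}\vr^{5/3}\le C\eps^{1/2}$. By H\"older's inequality,
\[
\frac1\eps\int_{L_\eps}\vr|u_n|
\le\frac1\eps\Big(\int_{L_\eps}\vr u_n^2\Big)^{\frac16}
\Big(\int_{L_\eps}\vr^{\frac53}\Big)^{\frac12}
\Big(\eps^2\int_{L_\eps}\frac{|\bu|^2}{d^2}\Big)^{\frac13}
\le C\Big(\int_{L_\eps}\frac{|\bu|^2}{d^2}\Big)^{\frac13},
\]
because $\frac1{12}+\frac14+\frac23=1$. By Hardy's inequality $\bu/d\in L^2(Q_T)$,
so the right-hand side tends to zero as $\eps\to0$.

Finally, test \eqref{inner} with $\varphi\,g(d/\eps)$. Here
$\varphi\in C^1_c((0,T)\times\Ov\Omega)$, and $g$ is smooth, vanishes near $0$ and
equals $1$ on $[1,\infty)$. The term containing $g'$ is at most
$C\eps^{-1}\int_{L_\eps}\vr|u_n|$ and vanishes in the limit. By weak continuity in
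time, \eqref{wcont} holds for $r=\vr B(s)$. The choice $B(s)=s$ gives condition
(ii) of Definition~\ref{d1}, and Theorem~\ref{t1} follows.

\end{document}
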